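\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cH}{\mathcal{H}}

\title[Large wave maps coupled to gravity]{Large data stability and decay for two dimensional wave maps coupled to gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that cylindrical gravitational waves of arbitrary amplitude, the Einstein--Rosen waves among them, are nonlinearly stable as solutions of the Einstein--wave map system in $1+2$ dimensions. This system is equivalent to the vacuum equations in $1+3$ dimensions with one translational Killing field. The perturbations have compactly supported matter, and need not be rotationally symmetric or polarized.

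There are two ingredients. First is a cancellation in the Cotton tensor, which makes the conformally rescaled equations regular at infinity even though the matter is not conformally invariant. Second is a perturbation theorem, which says that the solutions with a smooth conformal completion form an open set. The perturbed spacetimes are causally geodesically complete, they have a smooth null infinity ending in a regular point $i^+$, and the wave map decays at exactly the linear rate.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the system
\begin{equation}\label{eq:EWM}
\Ric(\tilde g)_{\mu\nu}=h_{ab}(\phi)\,\partial_\mu\phi^a\partial_\nu\phi^b,\qquad
\Box_{\tilde g}\phi^a+\Gamma^a_{bc}(\phi)\,\tilde g^{\mu\nu}\partial_\mu\phi^b\partial_\nu\phi^c=0,
\end{equation}
for a Lorentzian metric $\tilde g$ on a three dimensional manifold and a map $\phi$. The target is a simply connected symmetric space of non-positive curvature. We identify it with $(\R^N,h)$ through normal coordinates, and $\Gamma$ denotes its Christoffel symbols.

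The case of main interest is the hyperbolic plane $h=2\,d\varphi^2+\frac12e^{-4\varphi}d\omega^2$, based at $\varphi=\omega=0$. In that case \eqref{eq:EWM} says that
\begin{equation}\label{eq:4d}
g^{(4)}=e^{-2\varphi}\tilde g+e^{2\varphi}(dx^3+A)^2,\qquad dA=e^{-4\varphi}\star_{\tilde g}d\omega,
\end{equation}
solves the Einstein vacuum equations \cite{Mon}. This reduction is one of the principal motivations for studying two dimensional wave maps. It is conjectured that all asymptotically flat solutions are complete \cite{Kla}.

The classical large solutions are the \emph{cylindrical waves}. Let $\phi(t,r)$ be a smooth radial wave map on Minkowski space $\R^{1+2}$ whose data at $t=0$ vanish for $r\ge R$. Write $u=t-r$ and $v=t+r$. Then $\phi$ solves \eqref{eq:EWM} together with
\begin{equation}\label{eq:cyl}
\begin{gathered}
\tilde g=e^{2\gamma}(-dt^2+dr^2)+r^2d\theta^2,\\
\partial_v\gamma=r|\partial_v\phi|_h^2,\qquad \partial_u\gamma=-r|\partial_u\phi|_h^2,\qquad \gamma|_{r=0}=0 .
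\end{gathered}
\end{equation}
When $\phi$ takes values in a geodesic it is a free wave, and \eqref{eq:cyl} is an Einstein--Rosen wave \cite{ER}. For the hyperbolic plane the radial problem was solved by Christodoulou and Tahvildar-Zadeh \cite{CTZ1,CTZ2}, and the resulting spacetimes were studied in \cite{BCM,ABS}. There is no restriction on the amplitude.

Formula \eqref{eq:cyl} also shows what is hard about removing the symmetry. A free wave in two dimensions decays only like $t^{-1/2}$. The Ricci tensor therefore decays only like $t^{-1}$, and the first equation of \eqref{eq:EWM} has no null structure to improve this. As a result the metric does not approach the Minkowski metric. Outside the wave it is a flat cone of total angle $2\pi e^{-\gamma_\infty}$, where
\[
\gamma_\infty=\frac12\int_0^\infty\big(|\partial_t\phi|_h^2+|\partial_r\phi|_h^2\big)\,r\,dr .
\]
For a large wave this angle is arbitrarily small.

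On a fixed Minkowski background, Wong \cite{Wong} used hyperboloids and the Morawetz multiplier to prove small data global existence for the model wave map equation, with decay of $\phi$ itself up to a logarithm. Following Sideris \cite{Sid}, he also showed that large solutions which disperse are stable. For the coupled system, Huneau \cite{Hun} proved the stability of the trivial solution, using vector fields in a generalized wave gauge. Small energy equivariant solutions are treated in \cite{AGS}, and small data on compact surfaces of higher genus in \cite{CBM}. Luk and Oh \cite{LO} proved the stability of large dispersive solutions in $1+3$ dimensions, but their asymptotically flat setting excludes a translational symmetry.

To our knowledge the stability of a non-trivial cylindrical wave has remained open. So has the existence of a smooth conformal boundary for non-symmetric solutions of \eqref{eq:EWM}, even small ones. We prove the following.

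\begin{thm}\label{thm:main}
Let the target be the hyperbolic plane, and fix a cylindrical wave of any amplitude whose data vanish for $r\ge R$. There exists $\epsilon>0$ with the following property. Take a smooth initial data set for \eqref{eq:EWM} which is conical outside $R$, and which is within $\epsilon$ of the data of the cylindrical wave in $C^{10}(\{r\le R+1\})$. Then:
\begin{enumerate}
\item its maximal development is causally geodesically complete, and so is the vacuum spacetime \eqref{eq:4d};
\item there is a conformal factor $\Omega$ such that $\Omega^2\tilde g$ and $\Omega^{-1/2}\phi$ extend smoothly through the future null infinity of a hyperboloidal slice, and through a point $i^+$ at timelike infinity.
\end{enumerate}
The same conclusions for $(\tilde g,\phi)$ hold for every target if the background is an Einstein--Rosen wave.
\end{thm}

``Conical'' means that $\phi$ vanishes, and the geometry is that of a flat and possibly spinning cone, for $r\ge R$; see Definition \ref{def:conical}. In Section \ref{sec:data} we show that for a non-trivial background this is no restriction beyond compact support of the matter. Theorem \ref{thm:main} follows from a more general statement, Theorem \ref{thm:open}, in which the background is any solution that disperses.

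Our strategy is Friedrich's conformal method \cite{Fri}, which turns a global problem into Cauchy stability on a finite time interval. An exactly known exterior takes the place of an analysis at spatial infinity, as in \cite{Cor,CD}. The conformal method is normally applied to matter with trace-free stress tensor, such as the conformally coupled scalar field of \cite{Hub}. Wave maps are not of this kind, and their decay rate $\Omega^{1/2}$ is not a smooth function of $\Omega$. The new observation, in Section \ref{sec:conf}, is that in three spacetime dimensions all the singular terms cancel.

In closing, we point out what is not proved. We do not treat data far from the known dispersive solutions, so the completeness conjecture remains open. We also do not treat matter without compact support.

\section{Regular conformal equations}\label{sec:conf}

Let $(\tilde g,\phi)$ solve \eqref{eq:EWM}, let $\Omega$ be any positive function, and set
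\[
g=\Omega^2\tilde g,\qquad \phi=\Omega^{1/2}\psi .
\]
In this section we derive equations for $(g,\Omega,\psi)$ that contain neither negative nor fractional powers of $\Omega$. The main point is the equation \eqref{eq:C} for the curvature.

Indices are moved with $g$, and $\nabla$ and $\Box$ refer to $g$. The Schouten tensor, its trace, and the Cotton tensor are
\[
P=\Ric-\tfrac14\operatorname{Scal}\,g,\qquad J=P^\mu{}_\mu,\qquad C_{\mu\nu\rho}=\nabla_\mu P_{\nu\rho}-\nabla_\nu P_{\mu\rho}.
\]
In three dimensions $\Ric=P+Jg$ and $\nabla^\mu P_{\mu\nu}=\nabla_\nu J$. Moreover $P$ determines the whole curvature:
\begin{equation}\label{eq:riem}
[\nabla_\mu,\nabla_\nu]Y_\rho=(g_{\mu\rho}P_{\nu\sigma}-g_{\nu\rho}P_{\mu\sigma})Y^\sigma+P_{\mu\rho}Y_\nu-P_{\nu\rho}Y_\mu .
\end{equation}

Since the target is symmetric, $h$ is even and $\Gamma$ is odd in normal coordinates. By Whitney's theorem on even functions \cite{Whi}, there are smooth functions $H$ and $G$ on $\R\times\R^N$ such that
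\[
h(\Omega^{1/2}\psi)=H(\Omega,\psi),\qquad \Gamma(\Omega^{1/2}\psi)=\Omega^{1/2}G(\Omega,\psi)\qquad\text{for }\Omega\ge0 .
\]
We write $\langle\cdot,\cdot\rangle$ for the bilinear form $H$. Note that $H(0,\psi)$ is the Euclidean inner product for every $\psi$.

Let $n=d\Omega$, let $\psi_\mu=\nabla_\mu\psi$, and define $s$ by
\begin{equation}\label{eq:s}
n^\mu n_\mu=2\Omega s .
\end{equation}
We also use the abbreviations
\begin{equation}\label{eq:abbr}
\begin{gathered}
w_\mu=\Omega\psi_\mu+\tfrac12n_\mu\psi,\qquad \xi=n^\mu\psi_\mu+s\psi,\\
Q^{ab}=\Omega\,\psi^{a\mu}\psi^b_\mu+\psi^{(a}n^\mu\psi^{b)}_\mu+\tfrac12s\,\psi^a\psi^b,\qquad q=H_{ab}Q^{ab}.
\end{gathered}
\end{equation}
By \eqref{eq:s} these satisfy
\begin{equation}\label{eq:wid}
\partial_\mu\phi=\Omega^{-1/2}w_\mu,\qquad n^\mu w_\mu=\Omega\xi,\qquad w^{a\mu}w^b_\mu=\Omega Q^{ab}.
\end{equation}
Finally, collect the fields into
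\[
\bV=(\Omega,\,n,\,s,\,\psi,\,\nabla\psi,\,\nabla^2\psi,\,P).
\]

\begin{prop}\label{prop:conf}
There is a smooth function $\mathcal C$ of $(g,\bV)$, defined for all real values of $\Omega$, such that for every solution of \eqref{eq:EWM} and every $\Omega>0$,
\begin{align}
\nabla_\mu n_\nu&=-\Omega P_{\mu\nu}+\big(s-\tfrac14\Omega q\big)g_{\mu\nu}+\langle w_\mu,w_\nu\rangle,\label{eq:n}\\
\nabla_\mu s&=-P_{\mu\nu}n^\nu+\langle w_\mu,\xi\rangle-\tfrac14q\,n_\mu,\label{eq:ds}\\
\Box\psi^a&=\big(\tfrac12J-\tfrac18q\big)\psi^a-G^a_{bc}Q^{bc},\label{eq:psi}\\
C_{\mu\nu\rho}&=\mathcal C_{\mu\nu\rho}(g,\bV).\label{eq:C}
\end{align}
\end{prop}

\begin{rmk}
The physical Ricci tensor is $\Omega^{-1}\langle w_\mu,w_\nu\rangle$, and so a count of powers predicts $C\sim\Omega^{-2}$. The regularity of $C$ comes from cancellations. The last of them, \eqref{eq:Xsym} below, depends on the exponent in $\phi=\Omega^{1/2}\psi$ being exactly $\frac12$.
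\end{rmk}

\begin{proof}
The Schouten tensors of the two metrics are related by
\[
\tilde P=P+\Omega^{-1}\nabla n-\tfrac12\Omega^{-2}(n^\mu n_\mu)\,g .
\]
By \eqref{eq:EWM} and \eqref{eq:wid} we have $\Omega\tilde P_{\mu\nu}=\langle w_\mu,w_\nu\rangle-\frac14\Omega q\,g_{\mu\nu}$. This gives \eqref{eq:n}, whose trace is
\begin{equation}\label{eq:trace}
\Box\Omega=-\Omega J+3s+\tfrac14\langle w^\mu,w_\mu\rangle .
\end{equation}
Differentiating \eqref{eq:s} gives $n^\nu\nabla_\mu n_\nu=sn_\mu+\Omega\nabla_\mu s$. Insert \eqref{eq:n} and \eqref{eq:wid}, and divide by $\Omega$, to obtain \eqref{eq:ds}.

Next, by \eqref{eq:wid} and \eqref{eq:trace},
\begin{align*}
\Box_{\tilde g}\phi&=\Omega^3\nabla^\mu(\Omega^{-3/2}w_\mu)=\Omega^{3/2}\big(\nabla^\mu w_\mu-\tfrac32\xi\big)\\
&=\Omega^{3/2}\big(\Omega\Box\psi+\tfrac12(\Box\Omega-3s)\psi\big)=\Omega^{5/2}\big(\Box\psi-\tfrac12J\psi+\tfrac18q\psi\big).
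\end{align*}
The nonlinear term of the wave map equation equals $\Omega^{5/2}G^a_{bc}Q^{bc}$. This proves \eqref{eq:psi}.

For \eqref{eq:C}, take the curl of \eqref{eq:n} and use \eqref{eq:riem} with $Y=n$. The terms $n_\mu P_{\nu\rho}-n_\nu P_{\mu\rho}$ cancel. After using \eqref{eq:ds} we are left with
\[
\Omega\,C_{\mu\nu\rho}=X_{\mu\nu\rho}-X_{\nu\mu\rho},
\]
where
\[
X_{\mu\nu\rho}=\nabla_\mu\langle w_\nu,w_\rho\rangle+\big(\langle w_\mu,\xi\rangle-\tfrac12q\,n_\mu-\tfrac14\Omega\nabla_\mu q\big)g_{\nu\rho}.
\]
Expand the derivatives in $X$, and eliminate $\nabla n$ and $\nabla s$ by \eqref{eq:n} and \eqref{eq:ds}. This expresses $X$ as a smooth function of $(g,\bV)$. We now regard the entries of $\bV$ as independent variables, and evaluate this function at $\Omega=0$.

Put $\beta_\mu=\langle\psi,\psi_\mu\rangle$. At $\Omega=0$ we have $w_\mu=\frac12n_\mu\psi$ and
\[
\nabla_\mu w_\nu=n_\mu\psi_\nu+\tfrac12n_\nu\psi_\mu+\tfrac12\big(s\,g_{\mu\nu}+\tfrac14|\psi|^2n_\mu n_\nu\big)\psi .
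\]
Also $\nabla_\mu H=(\partial_\Omega H)\,n_\mu$, because $H(0,\cdot)$ is constant. Hence, for some scalar $c$,
\begin{align*}
\nabla_\mu\langle w_\nu,w_\rho\rangle={}&\tfrac12(\beta_\mu n_\nu n_\rho+n_\mu\beta_\nu n_\rho+n_\mu n_\nu\beta_\rho)\\
&+\tfrac14s|\psi|^2(g_{\mu\nu}n_\rho+g_{\mu\rho}n_\nu)+c\,n_\mu n_\nu n_\rho .
\end{align*}
The coefficient of $g_{\nu\rho}$ in $X$ is
\[
\tfrac12n_\mu\big(n^\sigma\beta_\sigma+s|\psi|^2\big)-\tfrac12n_\mu\big(n^\sigma\beta_\sigma+\tfrac12s|\psi|^2\big)=\tfrac14s|\psi|^2n_\mu .
\]
Adding the two, we find
\begin{equation}\label{eq:Xsym}
X_{\mu\nu\rho}\big|_{\Omega=0}=\tfrac32\,\beta_{(\mu}n_\nu n_{\rho)}+\tfrac34s|\psi|^2g_{(\mu\nu}n_{\rho)}+c\,n_\mu n_\nu n_\rho ,
\end{equation}
which is totally symmetric. So the smooth function $X_{\mu\nu\rho}-X_{\nu\mu\rho}$ vanishes on $\{\Omega=0\}$, and it is therefore $\Omega$ times a smooth function $\mathcal C$.
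\end{proof}

We record one consequence. Along an affinely parametrized null geodesic of $g$ with tangent $k$, equation \eqref{eq:n} reads
\begin{equation}\label{eq:ode}
\ddot\Omega=-\Omega P(k,k)+\langle w_k,w_k\rangle,\qquad w_k=\Omega\dot\psi+\tfrac12\dot\Omega\psi .
\end{equation}
Thus $|\ddot\Omega|\lesssim|\Omega|+|\dot\Omega|$ on compact sets. If $\Omega$ and $\dot\Omega$ both vanish at one point of a segment on which \eqref{eq:ode} holds, then $\Omega$ vanishes on the whole segment.

\section{Reduction to a system of wave equations}\label{sec:red}

We now fix the coordinates and the conformal factor, and obtain a standard hyperbolic system. Reductions of this type are known for the vacuum equations in four dimensions; see \cite{Pae}. We will not need a subsidiary system for the constraints, because Lemma \ref{lem:prop} replaces it.

A \emph{slab} is a manifold $M=[0,\tau_1]\times\Sigma$, where $\Sigma$ is a closed surface. We write $\tau$ for the first coordinate, and only consider metrics for which $d\tau$ is timelike. Fix such a metric $\hat g$, with connection $\hat\nabla$ and with $\hat J=J(\hat g)$. Let $\Lambda=\nabla-\hat\nabla$ be the difference tensor. Our gauge is
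\begin{equation}\label{eq:gauge}
g^{\alpha\beta}\Lambda^\mu_{\alpha\beta}=0,\qquad J(g)=\hat J .
\end{equation}

Given any smooth triple $(g,\Omega,\psi)$, define $s$ by \eqref{eq:trace} and put $\bU[g,\Omega,\psi]=(g,\bV)$. This is a smooth function of the $2$-jet of the triple, and involves no division by $\Omega$.

A collection of tensor fields $\bU$ is called \emph{physical} on an open set if the following hold there:
\begin{itemize}
\item $\Omega>0$, and $(\Omega^{-2}g,\Omega^{1/2}\psi)$ solves \eqref{eq:EWM};
\item $g$ satisfies \eqref{eq:gauge};
\item $\bU=\bU[g,\Omega,\psi]$.
\end{itemize}

\begin{prop}\label{prop:red}
There is a function $\mathcal F$, smooth wherever $g$ is Lorentzian and for all real $\Omega$, such that every physical $\bU$ satisfies
\begin{equation}\label{eq:red}
g^{\alpha\beta}\hat\nabla_\alpha\hat\nabla_\beta\bU=\mathcal F(p,\bU,\hat\nabla\bU),\qquad p\in M .
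\end{equation}
\end{prop}

\begin{proof}
Call an expression \emph{admissible} if it is a smooth function of $(p,\bU,\hat\nabla\bU)$. By the first condition in \eqref{eq:gauge}, $\Ric(g)$ equals $-\frac12g^{\alpha\beta}\hat\nabla_\alpha\hat\nabla_\beta g$ plus admissible terms. Since $\Ric=P+\hat Jg$, this is the equation for $g$.

We claim that $\Box\bV$ is admissible. By \eqref{eq:n} and \eqref{eq:ds}, the covariant derivatives of $\Omega$, $n$, $s$, $\psi$ and $\nabla\psi$ are smooth functions of $\bU$. Taking a divergence settles these five entries.

For $\nabla^2\psi$, commuting derivatives with \eqref{eq:riem} gives
\[
\Box\nabla^2\psi=\nabla^2\Box\psi+\nabla P*\nabla\psi+P*\nabla^2\psi ,
\]
where $*$ denotes contractions. The right side of \eqref{eq:psi} depends only on $\hat J$, $g$ and the five entries just treated. Its second covariant derivative is therefore admissible.

For $P$, the contracted Bianchi identity and \eqref{eq:C} give
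\[
\Box P_{\nu\rho}=\nabla^\mu\mathcal C_{\mu\nu\rho}+\nabla_\nu\nabla_\rho\hat J+P*P ,
\]
which is admissible. This proves the claim.

It remains to compare $\Box\bV$ with $g^{\alpha\beta}\hat\nabla_\alpha\hat\nabla_\beta\bV$. Up to admissible terms, their difference consists of contractions of $\bV$ with $g^{\alpha\beta}\hat\nabla_\alpha\Lambda^\lambda_{\beta\mu}$. The antisymmetrization $\hat\nabla_\alpha\Lambda^\lambda_{\beta\mu}-\hat\nabla_\mu\Lambda^\lambda_{\beta\alpha}$ is the difference of the two curvature tensors plus $\Lambda*\Lambda$, so it is admissible by \eqref{eq:riem}. Finally, by \eqref{eq:gauge},
\[
g^{\alpha\beta}\hat\nabla_\mu\Lambda^\lambda_{\alpha\beta}=-(\hat\nabla_\mu g^{\alpha\beta})\Lambda^\lambda_{\alpha\beta},
\]
which is admissible too.
\end{proof}

We use the following standard facts; see \cite{HKM,Rin,CB,CBG}.
\begin{itemize}
\item[(F1)] Consider a system of the form \eqref{eq:red}, or a semilinear wave system, possibly with a smooth source term. Smooth data on a spacelike surface launch a smooth local solution. Two solutions with the same data agree on the domain of dependence.
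\item[(F2)] Suppose that such a system has a smooth solution on a slab. Change the data smoothly by a small amount in $H^3\times H^2$, and the source by a small amount in $L^1_\tau H^2$. Then the new solution exists and is smooth on the whole slab, and it is close to the old one in $C^1$.
\item[(F3)] Smooth data for \eqref{eq:EWM} satisfying the constraint equations have a local development, unique up to isometry, and a unique maximal globally hyperbolic development.
\end{itemize}

The gauge \eqref{eq:gauge} can always be reached locally. Let $(g_0,\Omega_0,\psi_0)$ be a triple, $\Theta$ a positive function, and $\chi$ a local diffeomorphism into $M$. The triple
\begin{equation}\label{eq:change}
(g,\Omega,\psi)=\chi_*\big(\Theta^4g_0,\ \Theta^2\Omega_0,\ \Theta^{-1}\psi_0\big)
\end{equation}
represents the same pair $(\tilde g,\phi)$. It satisfies \eqref{eq:gauge} if and only if
\begin{equation}\label{eq:gfix}
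\begin{gathered}
\Box_{g_0}\chi^\mu+2\Theta^{-1}g_0^{\alpha\beta}\partial_\alpha\Theta\,\partial_\beta\chi^\mu+\hat\Gamma^\mu_{\kappa\lambda}(\chi)\,g_0^{\alpha\beta}\partial_\alpha\chi^\kappa\partial_\beta\chi^\lambda=0,\\
2\Box_{g_0}\Theta=J(g_0)\,\Theta-\hat J(\chi)\,\Theta^5 ,
\end{gathered}
\end{equation}
where $\hat\Gamma$ are the Christoffel symbols of $\hat g$. This is a semilinear wave system for $(\chi,\Theta)$.

For an open set $\cH\subset\{\tau=0\}$, let $D^+(\cH)$ be the set of $p\in M$ such that $J^-(p)\cap\{\tau=0\}\subset\cH$. It is open in $M$.

\begin{lem}\label{lem:prop}
Let $\bU$ be smooth on $M$, and suppose that $D=D^+(\cH)$ does not meet $\{\tau=\tau_1\}$. If $\bU$ solves \eqref{eq:red} on $D$ and is physical near $\cH$, then it is physical on $D$. In particular $\Omega>0$ on $D$.
\end{lem}

\begin{proof}
Let $\mathcal B$ be the set of points of $D$ that have no neighborhood on which $\bU$ is physical. It is closed in $D$. Suppose that it is not empty.

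We first touch $\mathcal B$ from the past with a spacelike surface, by the argument of \cite{CBG,Sbi}. Minimizing $\tau$ over the part of $\mathcal B$ in the compact past of one of its points, we find $p\in\mathcal B$ with $\tau(p)>0$ and $J^-(p)\cap\mathcal B=\{p\}$. Choose $\delta>0$ small, and then $p_+\in I^+(p)\cap D$ very close to $p$. The cap $J^-(p_+)\cap\{\tau\ge\tau(p)-\delta\}$ then lies in a convex normal neighborhood, and its base misses $\mathcal B$.

Let $p'$ maximize the Lorentzian distance to $p_+$ among the points of $\mathcal B$ in the cap. The maximum is positive. So the level set $S$ of the distance through $p'$ is a smooth spacelike surface, and near $p'$ the field $\bU$ is physical strictly to the past of $S$. By continuity, \eqref{eq:s} and \eqref{eq:n} hold up to $S$.

We claim that $\Omega(p')>0$. Otherwise $\Omega(p')=0$, and $n(p')$ is null or zero by \eqref{eq:s}. In either case there is a past directed null vector $k$ at $p'$ with $n(k)=0$. By \eqref{eq:ode}, $\Omega$ vanishes along the corresponding geodesic. But this geodesic enters the past of $S$, where $\Omega>0$.

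Hence $(\Omega^{-2}g,\Omega^{1/2}\psi)$ induces smooth data on $S$ near $p'$, and they satisfy the constraint equations. By (F3) the solution $(\tilde g,\phi)$ on the past side extends across $S$. On this extension solve \eqref{eq:gfix} with $g_0=\tilde g$, taking as Cauchy data on $S$ those of $(\chi,\Theta)=(\mathrm{id},\Omega^{1/2})$. By uniqueness the solution equals $(\mathrm{id},\Omega^{1/2})$ on the past side.

Formula \eqref{eq:change}, with $\Omega_0=1$ and $\psi_0=\phi$, now gives a physical field $\bU'$ near $p'$ that agrees with $\bU$ to the past of $S$. Both solve \eqref{eq:red}, so they agree near $p'$. This contradicts $p'\in\mathcal B$.
\end{proof}

\section{Decay of dispersive solutions}\label{sec:disp}

In this section we say what it means for a solution of \eqref{eq:EWM} to disperse, and draw the consequences. The definition plays the role of the dispersive solutions of \cite{Wong}, with smoothness of a conformal extension in place of weighted bounds.

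A solution of \eqref{eq:EWM} is flat wherever $\phi$ is constant. The model exteriors are the spinning cones \cite{DJH}
\begin{equation}\label{eq:cone}
\tilde g_{m,j}=-m^2(dt+j\,d\theta)^2+m^2dr^2+r^2d\theta^2,\qquad m>0,\quad j\in\R .
\end{equation}

\begin{defn}\label{def:conical}
An \emph{initial data set} is a smooth solution $(\bar g,K,\phi_0,\phi_1)$ of the constraint equations on $\R^2$. It is \emph{conical outside $R$} if on $\{r\ge R\}$ the fields $\phi_0$ and $\phi_1$ vanish, and $(\bar g,K)$ is induced on $\{t=0\}$ by some $\tilde g_{m,j}$ with $m|j|<R$.
\end{defn}

Cylindrical waves are conical, with $m=e^{\gamma_\infty}$ and $j=0$.

For a function $f(r)$ we have
\[
\tilde g_{m,j}^{-1}\big(d(t-f),d(t-f)\big)=m^{-2}\big(f'^2-1+m^2j^2r^{-2}\big).
\]
Choose $f$ with $f=0$ for $r\le R+1$, with $0\le f'<(1-m^2j^2r^{-2})^{1/2}$ for $r\ge R$, and with $f'=(1-br^{-2})^{1/2}$ for large $r$, where $b>m^2j^2$. For $r>R$ the graph $t=f(r)$ lies in the domain of dependence of $\{t=0,\ r>R\}$, where the solution is exactly \eqref{eq:cone}. Together with the part $r\le R+1$ of the initial surface it forms a spacelike surface, which we call a \emph{hyperboloid}. The same $f$ works for all nearby $(m,j)$.

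With $u=t-r$ and $x=1/r$ we have
\begin{equation}\label{eq:bondi}
x^2\tilde g_{m,j}=-m^2x^2(du+j\,d\theta)^2+2m^2(du+j\,d\theta)\,dx+d\theta^2 .
\end{equation}
This metric is smooth and Lorentzian across $x=0$, and it depends smoothly on $(m,j)$. The hyperboloid is smooth and spacelike up to $x=0$. On $x=0$ the gradient of $x$ is the future directed null vector $m^{-2}\partial_u$.

\begin{defn}\label{def:disp}
A conical initial data set is \emph{dispersive} if for some hyperboloid there are a slab $M$, a smooth triple $(g,\Omega,\psi)$ on $M$, and an open disc $\cH\subset\{\tau=0\}$ with smooth boundary, such that the following hold for $D=D^+(\cH)$.
\begin{enumerate}
\item The closure $\overline D$ does not meet $\{\tau=\tau_1\}$, and $\Omega>0$ on $D$.
\item $(D,\Omega^{-2}g,\Omega^{1/2}\psi)$ is a future development of the hyperboloid, the latter being identified with $\cH$.
\item Near $\partial\cH$ the functions $(u,x,\theta)$ extend to smooth coordinates on $M$. In them $\partial\cH\subset\{x=0\}$, and $\Omega/x$ is smooth and positive.
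\end{enumerate}
\end{defn}

We write $\partial D=\overline D\setminus D$. The definition says nothing about the shape of $\partial D$, which the equations determine.

\begin{prop}\label{prop:cons}
For a dispersive data set the following hold.
\begin{enumerate}
\item $\Omega=0$ on $\partial D$.
\item There is a point $i^+\in\partial D$ such that $D=I^-(i^+)$. On $\partial D\setminus\{i^+\}$ the covector $d\Omega$ is null and non-zero. At $i^+$ we have $d\Omega=0$, and $\nabla^2\Omega$ is a non-zero multiple of $g$.
\item The maximal development is future causally geodesically complete. If the target is the hyperbolic plane, so is the spacetime \eqref{eq:4d}.
\item $|\phi|\lesssim\Omega^{1/2}$ on $D$. Along every null geodesic of $\tilde g$ in $D$, with affine parameter $\sigma$, the quantity $\sigma^{1/2}\phi$ has a limit as $\sigma\to\infty$.
\end{enumerate}
\end{prop}

\begin{rmk}
In Minkowski space one can take $\Omega^{-1}=t^2-r^2$. The bound in (4) is then the decay rate of \cite{Wong} without the logarithm. The limit in (4) is the radiation field.
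\end{rmk}

\begin{proof}
By continuity, \eqref{eq:s}, \eqref{eq:n} and \eqref{eq:ds} hold on $\overline D$. If $p\in\overline D$, then $J^-(p)\subset\overline D$ and $I^-(p)\subset D$.

(1) Let $p\in\partial D$ with $\tau(p)>0$. Then $J^-(p)$ contains a point $e\in\partial\cH$, which is not in $I^-(p)$. So a null geodesic runs from $e$ to $p$ inside $\overline D$. Along it $\Omega\ge0$, and $\Omega(e)=0$, so $\dot\Omega(e)\ge0$. On the other hand $\nabla\Omega$ is future directed and null at $e$, so $\dot\Omega(e)\le0$. Hence $\dot\Omega(e)=0$, and \eqref{eq:ode} gives $\Omega(p)=0$.

(2) Let $p$ maximize $\tau$ on $\overline D$. Then $p\in\partial D$. Suppose that $n(p)\neq0$. Near $p$ the set $\{\Omega>0\}$ is then connected, meets $D$, and misses $\partial D$, so it is contained in $D$. Maximality forces $d\tau$ to be parallel to $n$ at $p$. This is impossible, because $n$ is null by \eqref{eq:s}. Thus $\partial D$ contains a critical point of $\Omega$.

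Let $p$ be any such point. By \eqref{eq:ode}, $\Omega$ vanishes on all past null geodesics from $p$. So the connected set $D$ misses the boundary of $I^-(p)$, and therefore $D=I^-(p)$. This determines $p$, and we call it $i^+$.

At $i^+$ equation \eqref{eq:n} reads $\nabla^2\Omega=sg$. By \eqref{eq:n} and \eqref{eq:ds}, the first derivatives of $(\Omega,n,s)$ are bounded on $\overline D$ by a constant times $|\Omega|+|n|+|s|$. If $s(i^+)$ were zero, then $\Omega$ would vanish identically on $D$.

(3) We treat the two statements together. A causal geodesic of \eqref{eq:4d} has a conserved momentum $\kappa$ along $\partial_{x^3}$, and a mass $\mu\ge0$. Reparametrize it by $d\sigma=e^{2\varphi}d\lambda$, where $\lambda$ is affine; this is harmless, as $\varphi$ is bounded. The geodesic projects to the trajectory $\mathsf x(\sigma)$ of a particle of charge $\kappa$ in the field $F=dA$, with potential $W=\frac12(e^{-4\varphi}\kappa^2+e^{-2\varphi}\mu^2)$. Its momentum $\pi=\tilde g(\dot{\mathsf x},\cdot)$ satisfies $\tilde g^{-1}(\pi,\pi)=-2W$. Causal geodesics of $\tilde g$ are the case where $\kappa=0$ and $W$ is constant.

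In $D$, and in terms of $g$, the equations of motion are
\[
\dot{\mathsf x}^\mu=\Omega^2\pi^\mu,\qquad \nabla_{\dot{\mathsf x}}\pi_\mu=2W\,\Omega^{-1}n_\mu-\partial_\mu W+\kappa F_{\mu\nu}\dot{\mathsf x}^\nu .
\]
Measure tensors with a fixed Riemannian metric on $M$. Then $|d\phi|\lesssim\Omega^{-1/2}$. Since $\star_{\tilde g}=\Omega^{-1}\star_g$ on one-forms, $|F|\lesssim\Omega^{-3/2}$. Since the curve is causal, $|\dot{\mathsf x}|\lesssim\dot\tau$. Therefore
\[
\frac{d}{d\sigma}|\pi|\lesssim(1+\dot\tau)\,|\pi|+\Omega^{-1},\qquad \Big|\frac{d}{d\sigma}\Omega^{-1}\Big|=|n^\mu\pi_\mu|\lesssim|\pi| .
\]
As $\int\dot\tau\,d\sigma\le\tau_1$, Gr\"onwall's inequality bounds $|\pi|+\Omega^{-1}$ on bounded intervals of $\sigma$. By (1), the trajectory then stays in a compact subset of $T^*D$ on such intervals. So it is future complete.

Between the initial surface and the hyperboloid lies the wedge $\{r\ge R+1,\ 0\le t\le f(r)\}$. There $\phi=0$ and the metric is \eqref{eq:cone}. A causal geodesic either leaves the wedge into $D$, or stays in it as a complete straight line. The union of the wedge and $D$ is thus a future complete development, and so it is the whole future of the maximal one.

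(4) The bound holds because $\psi$ is smooth on $M$. A null geodesic of $\tilde g$ is a null geodesic of $g$, with affine parameters related by $d\sigma=\Omega^{-2}d\lambda$. It reaches $\partial D$ at a finite value of $\lambda$, and there $\dot\Omega\ne0$ by \eqref{eq:ode}. So $\sigma\Omega$ has a finite limit, and hence so does $\sigma^{1/2}\phi=(\sigma\Omega)^{1/2}\psi$.
\end{proof}

\section{Perturbations of dispersive solutions}\label{sec:pert}

We can now state the precise form of the stability result. It assumes neither smallness nor symmetry of the background.

\begin{thm}\label{thm:open}
Let an initial data set be conical outside $R$ and dispersive. There exists $\epsilon>0$ such that every initial data set which is conical outside $R$, and within $\epsilon$ of the given one in $C^{10}(\{r\le R+1\})$, is dispersive.
\end{thm}

\begin{rmk}
The number of derivatives has not been optimized. The constant $\epsilon$ depends on the background.
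\end{rmk}

\begin{proof}
Put hats on the objects that Definition \ref{def:disp} provides for the background, and use $\hat g$ as the reference metric in \eqref{eq:gauge}. Let $\mathcal K$ be the closure of $\hat D$.

\emph{Step 1: the background near $\mathcal K$.}
The field $\hat\bU=\bU[\hat g,\hat\Omega,\hat\psi]$ is smooth on $M$ and physical on $\hat D$. So it solves \eqref{eq:red} with a smooth source $\mathcal E$ that vanishes to infinite order on $\mathcal K$. Take cutoffs $\zeta_\delta$ which equal $1$ near $\mathcal K$, are supported within distance $\delta$ of $\mathcal K$, and satisfy $|\partial^k\zeta_\delta|\lesssim\delta^{-k}$. Then $\zeta_\delta\mathcal E\to0$ in $C^\infty$ as $\delta\to0$.

By (F2) we can fix $\delta$ so that \eqref{eq:red}, with source $\mathcal E_1=(1-\zeta_\delta)\mathcal E$ and the Cauchy data of $\hat\bU$, has a smooth solution $\bU_1=(g_1,\bV_1)$ on $M$. By (F1), $\bU_1=\hat\bU$ on $\mathcal K$. Fix an open neighborhood $\mathcal N$ of $\mathcal K$ on which $\mathcal E_1=0$, and which does not meet $\{\tau=\tau_1\}$.

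We claim that
\begin{equation}\label{eq:usc}
\overline{D^+_g(\cH)}\subset\mathcal N\qquad\text{for every }g\text{ sufficiently close to }g_1\text{ in }C^0 .
\end{equation}
Let $p\notin\mathcal K$ with $\tau(p)>0$, and follow a $g_1$-timelike curve from $p$ down to $\{\tau=0\}$. Suppose that it meets $\mathcal K$. It first does so at a point of $\partial\hat D$, and that point is joined to $\partial\cH$ by a causal curve inside $\mathcal K$. Then the open set $I^-_{g_1}(p)$ meets $\partial\cH$. So in all cases some $g_1$-timelike curve joins $p$ to $\{\tau=0\}\setminus\overline\cH$.

This property is stable under small changes of $p$ and of the metric, and it keeps $p$ out of $\overline{D^+_g(\cH)}$. Points of $\{\tau=0\}\setminus\overline\cH$ are also stably excluded. Since $M\setminus\mathcal N$ is compact, \eqref{eq:usc} follows.

\emph{Step 2: the perturbed data.}
The parameters $(m,j)$ of the perturbed data are close to those of the background, so we may use the same function $f$. We identify a neighborhood of the perturbed hyperboloid with a neighborhood of $\cH$ in $M$ as follows. For $r\ge R+\frac23$ we match the coordinates $(t,r,\theta)$ of \eqref{eq:cone} in the two spacetimes. For $r\le R+\frac13$ we match the Gaussian normal coordinates of the two initial surfaces. In between we interpolate with a cutoff. Both identifications are the identity on the surface, and in the overlap their discrepancy depends smoothly on $(m,j)$ and is trivial for the background.

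Now set
\[
(g_0,\Omega_0,\psi_0)=\big(\hat\Omega^2\tilde g,\ \hat\Omega,\ \hat\Omega^{-1/2}\phi\big).
\]
Near $\partial\cH$ we have $\psi_0=0$, and $g_0$ is $(\hat\Omega/x)^2$ times the metric \eqref{eq:bondi}. So the triple extends smoothly to a neighborhood of $\overline\cH$ in $M$.

Its $6$-jet along $\overline\cH$ tends to that of the background as $\epsilon\to0$. In the exterior this is clear from \eqref{eq:bondi}. In the interior, the equations \eqref{eq:EWM} in Gaussian coordinates express the jet in terms of the data and their derivatives of order at most six.

Solve \eqref{eq:gfix} near $\overline\cH$, with the Cauchy data of $(\chi,\Theta)=(\mathrm{id},1)$. Let $\bU'$ be the field associated with the triple \eqref{eq:change}. It is smooth near $\overline\cH$, and physical where $\Omega>0$. For the background, $(\mathrm{id},1)$ is itself the solution.

Along $\overline\cH$, the equations \eqref{eq:gfix} express the $7$-jet of $\chi$ and the $6$-jet of $\Theta$ as smooth functions of the $6$-jet of $g_0$. Hence the $4$-jet of $\bU'-\hat\bU$ along $\overline\cH$ tends to zero with $\epsilon$. We extend the difference of the Cauchy data from $\overline\cH$ to $\Sigma$ by an extension operator that preserves smoothness and is bounded on Sobolev spaces. This gives smooth Cauchy data on $\Sigma$ which agree with those of $\bU'$ on $\overline\cH$, and which are close to those of $\bU_1$ in $H^3\times H^2$.

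\emph{Step 3: the perturbed solution.}
By (F2), for small $\epsilon$ these data launch a smooth solution $\bU=(g,\bV)$ of \eqref{eq:red} with source $\mathcal E_1$, defined on all of $M$ and close to $\bU_1$. Let $D=D^+_g(\cH)$. By \eqref{eq:usc}, $\overline D$ does not meet $\{\tau=\tau_1\}$, and $\bU$ solves \eqref{eq:red} without source on $D$.

By (F1), $\bU=\bU'$ on the part of $D$ where $\tau$ is small. So $\bU$ is physical near $\cH$, and by Lemma \ref{lem:prop} it is physical on all of $D$. This gives (1) and (2) of Definition \ref{def:disp}. The coordinates required in (3) are $(u,x,\theta)\circ\chi^{-1}$.
\end{proof}

\section{Cylindrical waves}\label{sec:cyl}

It remains to check that the large symmetric solutions satisfy Definition \ref{def:disp}. For Einstein--Rosen waves a conformal completion at null infinity appears in \cite{ABS}. We also need regularity at $i^+$, and we allow two polarizations.

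\begin{thm}\label{thm:cyl}
The data of a cylindrical wave are dispersive in each of the following cases:
\begin{enumerate}
\item $\phi$ takes values in a geodesic through the origin;
\item the target is the hyperbolic plane.
\end{enumerate}
\end{thm}

Case (2), but not case (1), uses the following theorem of Christodoulou and Tahvildar-Zadeh \cite{CTZ1,CTZ2}. Smooth radial data into the hyperbolic plane which are trivial outside a compact set launch a global smooth wave map on $\R^{1+2}$, and for $t\ge0$
\begin{equation}\label{eq:CTZ}
|\partial_v\phi|\lesssim(1+v)^{-3/2},\qquad |\partial_u\phi|\lesssim(1+v)^{-1/2}(1+|u|)^{-1}.
\end{equation}

Fix a hyperboloid. Translate $t$ so that the hyperboloid lies in $\{u\ge1\}$ and $\phi$ vanishes for $u\le1$ at large $v$. We use the inversion
\[
U=-\frac1u,\qquad V=-\frac1v,\qquad T=\frac{U+V}2,\qquad \rho=\frac{V-U}2,\qquad X=\rho\,(\cos\theta,\sin\theta).
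\]
It maps $\{u>0\}$ onto the cone $\{T<-|X|\}$. With $\Omega=UV=T^2-|X|^2$ we have $r=\rho/\Omega$, and $\Omega^2$ times the Minkowski metric is $-dT^2+|dX|^2$. Let $\psi=\Omega^{-1/2}\phi$ as before.

\begin{lem}\label{lem:radial}
In both cases of Theorem \ref{thm:cyl}, $\psi$ extends smoothly to the closed cone $\{T\le-|X|\}$, including its vertex.
\end{lem}

\begin{rmk}
The inversion takes the Morawetz vector field $K=u^2\partial_u+v^2\partial_v$ to $\partial_T$, and $\partial_T\psi=\Omega^{-1/2}(K+t)\phi$. So $\partial_T\psi$ is the twisted derivative of \cite{Wong}. The use of an inversion to prove decay goes back to Christodoulou \cite{Chr}.
\end{rmk}

\begin{proof}
Let $S=T\partial_T+X\cdot\nabla$ and $L_i=T\partial_i+X^i\partial_T$. For the present $\Omega$ we have $n^\mu\partial_\mu=-2S$ and $s=-2$. For radial $\psi$, \eqref{eq:abbr} therefore gives
\[
Q^{ab}=\sum_iL_i\psi^a\,L_i\psi^b-(S\psi^a+\psi^a)(S\psi^b+\psi^b).
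\]
By the conformal covariance of the flat wave operator, the wave map equation becomes
\begin{equation}\label{eq:flatpsi}
\Box\psi=-G(\Omega,\psi)\,Q=:\mathcal G(\Omega,Z),\qquad Z=(\psi,S\psi,L_1\psi,L_2\psi).
\end{equation}
The function $\mathcal G$ is smooth, and vanishes to second order at $Z=0$.

For $T_1\le-1$, the data on the disc $\{T=T_1,\ |X|<|T_1|\}$ are smooth and vanish near its boundary. In case (1), $\psi$ is a free wave, and we are done.

In case (2), integrating the second bound of \eqref{eq:CTZ} from the exterior shows that $\phi\to0$ along outgoing rays. Integrating the first bound from infinity then gives $|\phi|\lesssim v^{-1/2}$. On radial functions $S=-(u\partial_u+v\partial_v)$ and $L_i=(X^i/\rho)(u\partial_u-v\partial_v)$. Hence for $T\ge T_1$,
\begin{equation}\label{eq:Z}
|Z|\lesssim(uv)^{1/2}\big(|\phi|+u|\partial_u\phi|+v|\partial_v\phi|\big)\lesssim u^{1/2}\le|T|^{-1/2}.
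\end{equation}

On discs whose radii lie in a compact subset of $(0,\infty)$ we have, for $l\ge1$ and bounded $Z$, the Moser estimate
\begin{equation}\label{eq:moser}
\|\mathcal G(\Omega,Z)\|_{H^l}\lesssim\|Z\|_{L^\infty}\big(\|\psi\|_{H^{l+1}}+\|\partial_T\psi\|_{H^l}\big).
\end{equation}
Fix $T_2<0$, and apply the energy inequality on the cones $\{|X|\le|T|-\delta,\ T_1\le T\le T_2\}$. By \eqref{eq:Z} and \eqref{eq:moser} we obtain bounds for all derivatives of $\psi$, uniformly as $\delta\to0$. So $\psi$ is smooth up to the boundary of the cone, except possibly at the vertex.

At the vertex we use scaling. The functions $\psi_k(T,X)=2^{-k}\psi(2^{-k}T,2^{-k}X)$ also solve \eqref{eq:flatpsi}. By \eqref{eq:Z} they satisfy $|Z_k|\lesssim2^{-k/2}$ for $-2\le T\le-1$. Let
\[
e_k(T)^2=\sum_{|\alpha|\le2}\big\|\partial_{T,X}\nabla^\alpha\psi_k(T)\big\|^2_{L^2(|X|<|T|)} .
\]
The energy inequality and \eqref{eq:moser} give
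\[
e_k(-1)\le(1+C2^{-k/2})\,e_k(-2)+C2^{-k/2},
\]
while a change of variables gives $e_{k+1}(-2)\le\frac12e_k(-1)$. Hence $e_k(-1)\to0$.

So for large $k$ the data of $\psi_k$ on the closed unit disc at $T=-1$ are smooth, and small in $H^3\times H^2$. Extend them to small, smooth, compactly supported data. By (F2), applied to the zero solution, they launch a smooth solution of \eqref{eq:flatpsi} for $|T|\le1$. By (F1) it agrees with $\psi_k$ in the cone.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cyl}]
Extend $\psi$ to a smooth radial function on $\R^{1+2}$. In the inverted coordinates,
\[
g=\Omega^2\tilde g=e^{2\gamma}(-dT^2+d\rho^2)+\rho^2d\theta^2,
\]
and the equations \eqref{eq:cyl} become
\[
\partial_V\gamma=\rho\,\big|V\partial_V\psi+\tfrac12\psi\big|_H^2,\qquad \partial_U\gamma=-\rho\,\big|U\partial_U\psi+\tfrac12\psi\big|_H^2 .
\]
Since $\partial_\rho=\partial_V-\partial_U$ and $\gamma$ vanishes on the axis, inside the cone we have
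\[
\gamma(T,\rho)=\int_0^\rho\Big(\big|V\partial_V\psi+\tfrac12\psi\big|_H^2+\big|U\partial_U\psi+\tfrac12\psi\big|_H^2\Big)\,\rho'\,d\rho' .
\]
We use this formula to define $\gamma$ everywhere. The reflection $\rho\mapsto-\rho$ exchanges $U$ and $V$, so the sum in parentheses is smooth and even in $\rho$. Thus $\gamma$ is $\rho^2$ times a smooth radial function. It follows that
\[
g=-dT^2+|dX|^2+(e^{2\gamma}-1)(-dT^2+d\rho^2)
\]
is a smooth Lorentzian metric, including along the axis.

Near $V=0$ and $U<0$, the functions $u=-1/U$ and $x=UV/\rho$ form, with $\theta$, smooth coordinates, and $\Omega/x=\rho$. The hyperboloid is a radial spacelike graph $T=T_0(\rho)$ which is smooth up to its edge on $V=0$. Extend $T_0$ so that $|T_0'|<1$ and $T_0$ is constant for large $\rho$, and put $\tau=T-T_0(\rho)$.

The function $V$ is non-decreasing along future causal curves of $g$, and constant along ingoing radial null geodesics. So $D^+(\cH)=\{\tau\ge0,\ V<0\}$, which is bounded. Choose $\tau_1$ larger than the supremum of $\tau$ on this set. Finally cut off $\gamma$, $\Omega$ and $\psi$ far away, and identify the sides of a large square to make $\Sigma$ a torus. All the conditions of Definition \ref{def:disp} now hold.
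\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Theorem \ref{thm:cyl}, Theorem \ref{thm:open} and Proposition \ref{prop:cons}. The time reversal of a cylindrical wave is again a cylindrical wave, and this gives completeness to the past.
\end{proof}

\section{Extension to general compactly supported data}\label{sec:data}

Definition \ref{def:conical} prescribes the exterior in particular coordinates. We show here that near a non-trivial cylindrical wave this can always be arranged. Thus Theorem \ref{thm:main} covers every small perturbation whose matter has compact support in a fixed disc.

\begin{prop}\label{prop:ext}
Fix a non-trivial cylindrical wave whose data vanish for $r\ge R$. Consider a smooth solution of the constraint equations on $\{r\le R+1\}$ with $\phi_0=\phi_1=0$ for $r\ge R$. If it is sufficiently close to the background in $C^{12}$, then it agrees on $\{r\le R+\frac13\}$ with an initial data set that is conical outside $R+1$. The new data tend to the background in $C^{10}(\{r\le R+2\})$ as the given ones do in $C^{12}$.
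\end{prop}

\begin{proof}
On the annulus $R\le r\le R+1$, the constraints are the Gauss and Codazzi equations of a spacelike surface in $\R^{1+2}$. By the fundamental theorem of surface theory, the universal cover of the annulus has an immersion $\mathcal X$ into $\R^{1+2}$ that induces the data. It satisfies $\mathcal X(r,\theta+2\pi)=\mathsf h\,\mathcal X(r,\theta)$ for some Poincar\'e transformation $\mathsf h$. Once it is normalized at one point, $\mathcal X$ is obtained by integrating ordinary differential equations, so $\mathcal X$ and $\mathsf h$ depend continuously on the data.

For the background, $\mathsf h$ is a rotation through $2\pi/m_0$, where $m_0=e^{\gamma_\infty}>1$. This angle lies strictly between $0$ and $2\pi$. So every nearby $\mathsf h$ preserves a unique timelike line, which is close to the $t$-axis. After a Poincar\'e transformation close to the identity, $\mathsf h$ is a rotation through $2\pi/m$ composed with a time translation by $2\pi mj$, where $(m,j)$ is close to $(m_0,0)$.

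The map
\[
(t,r,\theta)\mapsto\big(m(t+j\theta),\ mr\cos(\theta/m),\ mr\sin(\theta/m)\big)
\]
pulls the Minkowski metric back to $\tilde g_{m,j}$, and turns $\mathsf h$ into $\theta\mapsto\theta+2\pi$. Hence $\mathcal X$ descends to an embedding of the annulus into the spacetime \eqref{eq:cone}, and this embedding is close to the inclusion of $\{t=0\}$. Interpolate between the two on $R+\frac13\le r\le R+\frac23$. The interpolated surface is spacelike and lies in a flat spacetime, so its induced data satisfy the vacuum constraints.
\end{proof}

\begin{rmk}
Perturbations without symmetry are plentiful. Suppose that the background has $\phi_1=0$, so that $K=0$. Let $\phi_0'$ be any smooth map that vanishes for $r\ge R$ and is close to $\phi_0$ in $C^{13}$. For data with $K=0$ and $\phi_1=0$, the only constraint is that the scalar curvature equal $|d\phi_0'|^2$. The metric $e^{2\lambda}\bar g$ satisfies it exactly when
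\[
2\Delta_{\bar g}\lambda=|d\phi_0|^2_{\bar g}-|d\phi_0'|^2_{\bar g}.
\]
This is a linear equation, and we solve it on $\{r\le R+1\}$ with zero boundary values. Proposition \ref{prop:ext} and Theorem \ref{thm:main} then produce a complete vacuum spacetime for every such $\phi_0'$, whatever its angular dependence and polarization.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{AGS} L.~Andersson, N.~Gudapati and J.~Szeftel, \emph{Global regularity for the $2+1$ dimensional equivariant Einstein-wave map system}, Ann. PDE \textbf{3} (2017).

\bibitem{ABS} A.~Ashtekar, J.~Bi\v c\'ak and B.~G.~Schmidt, \emph{Asymptotic structure of symmetry-reduced general relativity}, Phys. Rev. D \textbf{55} (1997), 669--686.

\bibitem{BCM} B.~K.~Berger, P.~T.~Chru\'sciel and V.~Moncrief, \emph{On ``asymptotically flat'' space-times with $G_2$-invariant Cauchy surfaces}, Ann. Physics \textbf{237} (1995), 322--354.

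\bibitem{CB} Y.~Choquet-Bruhat, \emph{General Relativity and the Einstein Equations}, Oxford University Press, 2009.

\bibitem{CBG} Y.~Choquet-Bruhat and R.~Geroch, \emph{Global aspects of the Cauchy problem in general relativity}, Comm. Math. Phys. \textbf{14} (1969), 329--335.

\bibitem{CBM} Y.~Choquet-Bruhat and V.~Moncrief, \emph{Future global in time Einsteinian spacetimes with $U(1)$ isometry group}, Ann. Henri Poincar\'e \textbf{2} (2001), 1007--1064.

\bibitem{Chr} D.~Christodoulou, \emph{Global solutions of nonlinear hyperbolic equations for small initial data}, Comm. Pure Appl. Math. \textbf{39} (1986), 267--282.

\bibitem{CTZ1} D.~Christodoulou and A.~S.~Tahvildar-Zadeh, \emph{On the regularity of spherically symmetric wave maps}, Comm. Pure Appl. Math. \textbf{46} (1993), 1041--1091.

\bibitem{CTZ2} D.~Christodoulou and A.~S.~Tahvildar-Zadeh, \emph{On the asymptotic behavior of spherically symmetric wave maps}, Duke Math. J. \textbf{71} (1993), 31--69.

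\bibitem{CD} P.~T.~Chru\'sciel and E.~Delay, \emph{Existence of non-trivial, vacuum, asymptotically simple spacetimes}, Class. Quantum Grav. \textbf{19} (2002), L71--L79.

\bibitem{Cor} J.~Corvino, \emph{Scalar curvature deformation and a gluing construction for the Einstein constraint equations}, Comm. Math. Phys. \textbf{214} (2000), 137--189.

\bibitem{DJH} S.~Deser, R.~Jackiw and G.~'t~Hooft, \emph{Three-dimensional Einstein gravity: dynamics of flat space}, Ann. Physics \textbf{152} (1984), 220--235.

\bibitem{ER} A.~Einstein and N.~Rosen, \emph{On gravitational waves}, J. Franklin Inst. \textbf{223} (1937), 43--54.

\bibitem{Fri} H.~Friedrich, \emph{On the existence of $n$-geodesically complete or future complete solutions of Einstein's field equations with smooth asymptotic structure}, Comm. Math. Phys. \textbf{107} (1986), 587--609.

\bibitem{Hub} P.~H\"ubner, \emph{General relativistic scalar-field models and asymptotic flatness}, Class. Quantum Grav. \textbf{12} (1995), 791--808.

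\bibitem{HKM} T.~J.~R.~Hughes, T.~Kato and J.~E.~Marsden, \emph{Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity}, Arch. Rational Mech. Anal. \textbf{63} (1977), 273--294.

\bibitem{Hun} C.~Huneau, \emph{Stability of Minkowski space-time with a translation space-like Killing field}, Ann. PDE \textbf{4} (2018).

\bibitem{Kla} S.~Klainerman, lecture slides on open problems, \texttt{web.math.princeton.edu/\~{}seri/losangeles}.

\bibitem{LO} J.~Luk and S.-J.~Oh, \emph{Global nonlinear stability of large dispersive solutions to the Einstein equations}, Ann. Henri Poincar\'e \textbf{23} (2022), 2391--2521.

\bibitem{Mon} V.~Moncrief, \emph{Reduction of Einstein's equations for vacuum space-times with spacelike $U(1)$ isometry groups}, Ann. Physics \textbf{167} (1986), 118--142.

\bibitem{Pae} T.-T.~Paetz, \emph{Conformally covariant systems of wave equations and their equivalence to Einstein's field equations}, Ann. Henri Poincar\'e \textbf{16} (2015), 2059--2129.

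\bibitem{Rin} H.~Ringstr\"om, \emph{The Cauchy Problem in General Relativity}, European Mathematical Society, 2009.

\bibitem{Sbi} J.~Sbierski, \emph{On the existence of a maximal Cauchy development for the Einstein equations: a dezornification}, Ann. Henri Poincar\'e \textbf{17} (2016), 301--329.

\bibitem{Sid} T.~C.~Sideris, \emph{Global existence of harmonic maps in Minkowski space}, Comm. Pure Appl. Math. \textbf{42} (1989), 1--13.

\bibitem{Whi} H.~Whitney, \emph{Differentiable even functions}, Duke Math. J. \textbf{10} (1943), 159--160.

\bibitem{Wong} W.~W.~Y.~Wong, \emph{Small data global existence and decay for two dimensional wave maps}, arXiv:1712.07684.

\end{thebibliography}

\end{document}
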